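# Enumerating Projections of Homomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** The answers to a conjunctive query are projections of the homomorphisms from one relational structure to another. For queries of bounded tree width they can be enumerated with a delay polynomial in the size of the database. A delay essentially independent of the database, after fixed-parameter tractable preprocessing, has been known under the additional condition of free-connexity, which fails already for star queries. We show that this condition can be dropped at the price of a polylogarithmic factor. Every class of queries whose cores have bounded submodular width can be enumerated deterministically with polylogarithmic delay, in any lexicographic order or in order of increasing weight. Under the Exponential Time Hypothesis, this gives a complete classification for self-join-free queries and, for ranked enumeration, for all conjunctive queries. Whether the delay can be made constant remains open.

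## 1. Introduction

Conjunctive queries are the basic queries of relational databases. Since the work of Chandra and Merlin [11] it has been customary to view such a query as a structure $\mathbb A$ with a set $Y$ of *free* elements. Its answers in a database $\mathbb B$ are the restrictions to $Y$ of the homomorphisms from $\mathbb A$ to $\mathbb B$. There may be exponentially many answers, so an evaluation algorithm is judged by its preprocessing time and by the *delay* between consecutive answers.

We ask for which classes of queries the delay can be made essentially independent of the size $N$ of the database. The preprocessing should be *fixed-parameter tractable* (FPT), that is, take time $f(\mathbb A)N^{O(1)}$ with one exponent for the whole class. The answers therefore cannot be computed in advance.

Bulatov, Dalmau, Grohe and Marx [8] showed that bounded tree width gives a delay polynomial in $N$; see also Greco and Scarcello [18]. Constant delay has been obtained from *free-connex* tree decompositions, in which the bags of some connected subtree cover exactly the free elements. Bagan, Durand and Grandjean [5] did this for bounded free-connex tree width, and Berkholz and Schweikardt [6] for bounded free-connex submodular width. The latter result is tight for self-join-free queries in which all elements are free, by a theorem of Marx [23]. For queries with projections it leaves a gap: the classes that have bounded submodular width, but not bounded free-connex submodular width.

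The simplest class in this gap consists of the *star queries*
$$\exists z\;\big(R_1(z,y_1)\wedge\dots\wedge R_k(z,y_k)\big).$$
They have tree width 1, but every free-connex decomposition has a bag containing all the $y_i$. The known tradeoff for them is preprocessing $O(N^{1+(k-1)\varepsilon})$ and delay $O(N^{1-\varepsilon})$, for $0\le\varepsilon\le1$ [22], with instance-dependent refinements in [14]. If the exponent of the preprocessing is fixed, this delay approaches $N$ as $k$ grows. The situation is similar for *ranked* enumeration, where answers must appear in order of increasing total weight. There the known delay for acyclic queries with projections is $O(N\log N)$, with a similar tradeoff for stars [15].

Our main algorithmic result closes the gap up to a polylogarithmic factor. If the cores of the queries in a class have bounded submodular width, then FPT preprocessing suffices for delay $f(\mathbb A)\log^{O(1)}N$ (Theorem 5.4). The algorithm is deterministic and needs no form of free-connexity. It can follow any lexicographic order using FPT space, and it can also perform ranked enumeration. For bounded tree width, the dependence on the query is polynomial as well.

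Known hardness results then give two classifications of recursively enumerable classes, under the Exponential Time Hypothesis (Theorem 6.2). A class of self-join-free queries can be enumerated with polylogarithmic delay if and only if it has bounded submodular width. An arbitrary class can be enumerated in ranked order with polylogarithmic delay if and only if its cores have bounded submodular width.

The algorithm has some resemblance to that of [8]. There, every homomorphism receives an *index* in a chain of endomorphisms, and the search visits only partial solutions that are certain to extend. In a further argument of [8], solutions that come for free pay for an expensive search. We use a form of this last idea. Our index is the first node of the decomposition below which an answer is not assembled from a short list of standard pieces. Exchanging that part of the answer for standard pieces gives many other answers, and these pay for finding the rest of it by slow backtracking.

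It then remains to compute many unions of a few sets. We do this with Coppersmith's rectangular matrix multiplication [13]. Eisenbrand and Grandoni [16] used rectangular products in a related way for dominating sets, and Amossen and Pagh [4] used matrix multiplication for projections of joins. Combining such products with sparse recovery is an idea of Iwen and Spencer [20] and of Abboud, Bringmann, Fischer and Künnemann [1]. Storing answers to even out the delay is also standard [9, 10].

Our results have three limitations. The setting of [6] asks for *constant* delay, and we do not remove the polylogarithmic factor. For unordered enumeration of queries with self-joins we prove only the upper bound. Finally, the exponent of the preprocessing is large, and we have not tried to reduce it.

## 2. Preliminaries

**Structures and queries.** Structures are finite and relational, with relations of positive arity. The universes of $\mathbb A$ and $\mathbb B$ are the nonempty sets $A$ and $B$, and $N\ge2$ is the size of $\mathbb B$ when its tuples are listed explicitly. A *query* is a pair $(\mathbb A,Y)$ with $Y=\{y_1,\dots,y_k\}\subseteq A$, in which every element of $A$ occurs in a tuple. It is *self-join-free* if no relation of $\mathbb A$ has more than one tuple. An *answer* is a mapping $Y\to B$ that extends to a homomorphism $\mathbb A\to\mathbb B$.

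**Cores.** A *core* of $(\mathbb A,Y)$ is a minimal substructure $\mathbb A'$ that contains $Y$ and receives a homomorphism from $\mathbb A$ fixing $Y$ pointwise. It is unique up to isomorphism and can be computed by brute force. The following facts are standard [11].

**Observation 2.1.** *The queries $(\mathbb A,Y)$ and $(\mathbb A',Y)$ have the same answers. Every endomorphism of $\mathbb A'$ that fixes $Y$ pointwise is an automorphism.*

**Decompositions.** The *hypergraph* of $\mathbb A$ has vertex set $A$ and an edge $\{a_1,\dots,a_r\}$ for each tuple $(a_1,\dots,a_r)$ of $\mathbb A$. A *tree decomposition* is a tree with a bag $\chi(t)\subseteq A$ at every node $t$. Every edge must lie in some bag, and the nodes whose bags contain a given element must form a subtree. The *tree width* is the least possible value of $\max_t|\chi(t)|-1$. The *submodular width* is
$$\sup_g\ \min_{\chi}\ \max_t\ g(\chi(t)),$$
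where $\chi$ ranges over tree decompositions and $g$ over monotone submodular functions with $g(\emptyset)=0$ and $g(e)\le1$ for all edges $e$. Neither width depends on $Y$.

A *tabled decomposition* is a tree decomposition with a table of mappings $\chi(t)\to B$ at every node $t$. Its *solutions* are the mappings $A\to B$ whose restriction to each bag is in the corresponding table. We use the outcome of Marx's splitting procedure [23], in the form developed in [6, Section 4]; see also [2].

**Theorem 2.2 ([23, 6]).** *For every $w$ there are a computable $f$ and an algorithm with the following property. Given $\mathbb A$ of submodular width at most $w$ and $\mathbb B$, it computes in time $f(\mathbb A)N^{O(1)}$ at most $f(\mathbb A)$ tabled decompositions of $\mathbb A$, each with at most $f(\mathbb A)$ nodes. The union of their sets of solutions is the set of homomorphisms $\mathbb A\to\mathbb B$.*

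**Enumeration problems.** For a class $\mathcal Q$ of queries we consider the following problems.

> $\mathrm{CQE}(\mathcal Q)$
> *Instance:* $(\mathbb A,Y)\in\mathcal Q$ and a structure $\mathbb B$.
> *Problem:* Output every answer once.

> $\mathrm{RCQE}(\mathcal Q)$
> *Instance:* As above, with a weight $\mathrm{wt}_y(d)\in\{0,\dots,2^\beta-1\}$ for all $y\in Y$ and $d\in B$.
> *Problem:* Output every answer $x$ once, in nondecreasing order of $\sum_{y\in Y}\mathrm{wt}_y(x(y))$.

In the *lexicographic* version of $\mathrm{CQE}(\mathcal Q)$, the input includes linear orders on $Y$ and $B$, and the output must follow the resulting lexicographic order. In the unweighted problems we put $\beta=0$.

A problem is solvable *with polylogarithmic delay* if, for some computable $f$ and constant $c$, a deterministic algorithm solves it as follows. It preprocesses for time $f(\mathbb A)(N+\beta)^c$. Afterwards it spends time at most $f(\mathbb A)(\beta+\log N)^c$ before the first answer, between consecutive answers, and after the last. We use a RAM with logarithmic costs. Interleaving two computations, or stopping one after a prescribed time, costs only logarithmic factors.

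**Algebraic tools.** We need two results on computation over a prime field $\mathbb F_p$. The first is due to Coppersmith, and its algorithm is set out in the appendix of Williams [25].

**Theorem 2.3 ([13, 25]).** *If $m\le\sigma^{0.172}$, then a $\sigma\times m$ matrix and an $m\times\sigma$ matrix over $\mathbb F_p$ can be multiplied deterministically in time $\sigma^2\log^{O(1)}(\sigma p)$.*

The second is the fast solution of transposed Vandermonde systems [21].

**Lemma 2.4.** *Given distinct $z_1,\dots,z_h\in\mathbb F_p$ and the sums $s_e=\sum_ic_iz_i^e$ for $0\le e<h$, where $0^0=1$, the coefficients $c_1,\dots,c_h$ can be found in time $h\log^{O(1)}p$.*

*Proof.* Put $P(X)=\prod_i(X-z_i)$ and $G(X)=P(X)\sum_ic_i/(X-z_i)$. Expanding in powers of $1/X$ shows that $G$ is the polynomial part of $P(X)\sum_{e<h}s_eX^{-e-1}$. Moreover, $c_i=G(z_i)/P'(z_i)$. Fast polynomial multiplication and multipoint evaluation [17] give the bound, since $h\le p$. ∎

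## 3. Networks

We first put decompositions into a form in which the free elements sit at the leaves.

A *network* has a rooted tree in which the root is an inner node and every inner node $v$ has two children $v'$ and $v''$. It also has:

1. pairwise disjoint sets $Q_v$ of *states*, one for every node $v$;
2. a relation $R_v\subseteq Q_v\times Q_{v'}\times Q_{v''}$ for every inner node $v$;
3. a nonnegative integer weight for every state of a leaf.

A *run* chooses a state at every node so that all the relations $R_v$ hold. The *word* of a run is its restriction to the leaves. The weight $\mathrm{wt}$ of an assignment of states to some leaves is the sum of the weights of these states. We write $n$ for the number of nodes and $m$ for the *size*, which is the total number of nodes, states and triples.

Apart from the weights, networks are a form of structured DNNF circuits [24]. When every word has a single run, very efficient enumeration is known [3]. The difficulty here is that one word can have many runs.

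**Example 3.1.** For a star query, take a path of inner nodes and attach a leaf for every $y_i$. The state of each inner node is the value of $z$. The words then form the set
$$\bigcup_{d\in B}\ \{d_1:(d,d_1)\in R_1^{\mathbb B}\}\times\dots\times\{d_k:(d,d_k)\in R_k^{\mathbb B}\}.$$
Each product is easy to enumerate, but an answer may lie in as many as $|B|$ of them.

**Lemma 3.2.** *Suppose we are given $Y$, weights $\mathrm{wt}_y$, and a tabled decomposition with $\nu$ nodes and at most $K$ mappings per table. In polynomial time we can construct a network with $n=O(\nu+|Y|)$ nodes and size $O(n(K+|B|)^3)$ whose words correspond bijectively to the restrictions of the solutions to $Y$. The correspondence preserves weights, and the value of each $y\in Y$ is the state of a separate leaf.*

*Proof.* Root the decomposition. For every $y\in Y$, attach a new leaf with bag $\{y\}$ to a node whose bag contains $y$. Its table contains all mappings $y\mapsto d$, with weights $\mathrm{wt}_y(d)$. By making copies of nodes, with the same bags and tables, arrange that no node has more than two children. Give every node other than the new leaves exactly two children by attaching leaves with empty bags. Each of these has one mapping, of weight 0.

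The states of a node are the mappings in its table. Let $R_v$ contain the triples $(q,q',q'')$ in which $q$ agrees with both $q'$ and $q''$ on common elements. The bags containing any one element form a subtree, so runs correspond to solutions. The word of a run records exactly the values on $Y$. ∎

## 4. Listing the words of a network

Fix a network and an integer $\tau\ge0$. Let $S$ be the set of words of the network, and $S_\tau$ the set of those of weight at most $\tau$. Let $b$ bound the bit length of $\tau$ and of the weight of any assignment to the leaves. In this section $\widetilde O$ hides a factor polynomial in $n+b+\log m$. Note that $\log|S|\le n\log m$ when $S\neq\emptyset$. We will list $S_\tau$ in a total time that is nearly linear in $|S_\tau|$, apart from an additive polynomial term.

An *inner word* at a node $v$ assigns states to the leaves of the subtree rooted at $v$. A *context* at $v$ assigns states to all other leaves. Every word $x$ splits as $x=\xi z$, with a context $\xi$ and an inner word $z=x|_v$.

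For $q\in Q_v$, let $L(q)$ be the set of inner words of those runs of the subtree that have state $q$ at $v$. The *truncation* at $v$ is obtained by deleting the proper descendants of $v$ and the relation $R_v$. For a context $\xi$, let $I(\xi)$ be the set of states taken at $v$ by runs of the truncation that agree with $\xi$. Then
$$\xi z\in S\quad\Longleftrightarrow\quad z\in L(q)\text{ for some }q\in I(\xi).\tag{1}$$
Dynamic programming on the tree computes $I(\xi)$ from $\xi$, and the set $\{q\in Q_v: z\in L(q)\}$ from $z$, in time $\widetilde O(m)$.

Put $\theta=m^6$. Order the inner words at each node by weight, and break ties lexicographically, reading the leaves from left to right. Let $F(q)$ consist of the first $\theta$ words of $L(q)$, or of all of them if there are fewer. Let $\kappa(q)$ be the largest weight in $F(q)$ if $|F(q)|=\theta$, and $\infty$ otherwise.

**Lemma 4.1.** *All the sets $F(q)$ can be computed in time $\widetilde O(m^{13})$.*

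*Proof.* At a leaf, $F(q)=\{q\}$. At an inner node $v$, we claim that $F(q)$ consists of the first $\theta$ words (or all the words, if there are fewer) of
$$\bigcup_{(q,q',q'')\in R_v}F(q')\times F(q'')\ \subseteq\ L(q).$$
Indeed, suppose that $z'z''\in L(q')\times L(q'')$ for such a triple and that $z'\notin F(q')$. Then the $\theta$ words of $F(q')\times\{z''\}$ belong to $L(q)$ and precede $z'z''$. Hence $z'z''\notin F(q)$. The case $z''\notin F(q'')$ is symmetric. Working upwards, we generate and sort at most $m\theta^2$ candidates in all. ∎

The *standard* words at $v$ are the members of
$$U_v=\bigcup_{q\in Q_v}F(q).$$
There are at most $m\theta$ of them. The *index* of a word $x\in S$ is the first node $v$, in postorder, for which $x|_v$ is not standard. A word without an index is standard at the root, so there are only polynomially many such words.

Call a context $\xi$ at $v$ *rich* if $\mathrm{wt}(\xi)+\kappa(q)\le\tau$ for some $q\in I(\xi)$. The next lemma splits every word that has an index into a rich context and a piece from a set of polynomial size.

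**Lemma 4.2.** *Let $x\in S_\tau$ have index $v$, and write $x=\xi z$ at $v$. Then $v$ is an inner node, $z\in U_{v'}\times U_{v''}$, and $\xi$ is rich.*

*Proof.* Every inner word at a leaf is standard, so $v$ is an inner node. Its children precede it in postorder, which gives $z\in U_{v'}\times U_{v''}$. By (1) there is a $q\in I(\xi)$ with $z\in L(q)$. Since $z$ is not standard, $z\notin F(q)$. Thus $|F(q)|=\theta$ and $\kappa(q)\le\mathrm{wt}(z)$, so $\mathrm{wt}(\xi)+\kappa(q)\le\mathrm{wt}(x)\le\tau$. ∎

Rich contexts are so much rarer than words that we can afford to find them slowly.

**Lemma 4.3.** *The number $r_v$ of rich contexts at $v$ is at most $|S_\tau|/\theta$. Given $\kappa$, they can be listed in time $\widetilde O((r_v+1)m^2)$.*

*Proof.* If $q$ witnesses that $\xi$ is rich, then (1) shows that the $\theta$ words $\xi z$ with $z\in F(q)$ belong to $S_\tau$. Different contexts give disjoint sets of words. This proves the bound.

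Regard $v$ as a leaf of the truncation, with weights $\kappa(q)$. A partial context extends to a rich one exactly when some run of the truncation agrees with it and has weight at most $\tau$. Dynamic programming decides this in time $\widetilde O(m)$. Assign the leaves outside the subtree one at a time, and keep only the assignments that pass this test. If there is a rich context, every node of the resulting search tree lies on a path to one, and at most $m$ states are tested along each such path. ∎

By (1), the completions of a context $\xi$ form a union of the sets $L(q)$ with $q\in I(\xi)$. Computing each union separately could cost $m$ times its size. We therefore compute many unions together. The next lemma is a deterministic instance of the method of [20, 1].

**Lemma 4.4.** *Let $m\ge2$. Given sets $C_1,\dots,C_m\subseteq\{0,\dots,u-1\}$ and $I_1,\dots,I_r\subseteq\{1,\dots,m\}$, all the unions $X_j=\bigcup_{i\in I_j}C_i$ can be computed in time*
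$$\Big(\sum_j|X_j|+rm^6+mu^2+um^6+m^{12}\Big)\log^{O(1)}(m+u+r).$$

*Proof.* Let $h=\lceil\log_2u\rceil$ and $\sigma=m^6$. Use a sieve to find a prime $p$ with $\max(m,2u)<p\le2\max(m,2u)$. For $0\le g\le h$, put
$$C_i^g=\{\lfloor z/2^{h-g}\rfloor:z\in C_i\},\qquad X_j^g=\bigcup_{i\in I_j}C_i^g.$$
Then $X_j^h=X_j$ and $|X_j^g|\le|X_j|$. The sets $X_j^0\subseteq\{0\}$ are found directly. It suffices to pass from level $g-1$ to level $g$ within the stated time.

The set $K_j=\{2z,2z+1:z\in X_j^{g-1}\}$ contains $X_j^g$. Its members are less than $2u$, and so are distinct in $\mathbb F_p$. Its size $k_j$ is at most $\min(2|X_j|,2u)$. Let $c_j(z)$ be the number of $i\in I_j$ with $z\in C_i^g$. As $c_j(z)\le m<p$, we have $z\in X_j^g$ exactly when $c_j(z)\neq0$ in $\mathbb F_p$. By Lemma 2.4, we can determine all these numbers within the stated time once we know
$$s_{j,e}=\sum_{z\in K_j}c_j(z)z^e=\sum_{i\in I_j}\ \sum_{z\in C_i^g}z^e\qquad(0\le e<k_j).$$

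Let $E$ be the $r\times m$ incidence matrix of the sets $I_j$. Let $P$ be the $m\times2u$ matrix with $P_{i,e}=\sum_{z\in C_i^g}z^e$, which takes $O(mu^2)$ field operations to compute. Then $s_{j,e}=(EP)_{j,e}$. So we need the first $k_j$ entries of row $j$ of $EP$.

Sort the rows by decreasing $k_j$ and divide them into groups of $\sigma$ consecutive rows. Let $k_{(t)}$ be the largest $k_j$ in group $t$. For this group compute the first $\sigma\lceil k_{(t)}/\sigma\rceil$ columns, in blocks of size $\sigma\times\sigma$, padding $E$ and $P$ with zeros where necessary. Since $m\le\sigma^{0.172}$, Theorem 2.3 computes each block in polylogarithmic time per entry.

We have $k_{(1)}\le2u$. For $t>1$, the number $\sigma k_{(t)}$ is at most the sum of the $k_j$ in group $t-1$. Hence the number of entries computed is at most
$$\sum_t\sigma(k_{(t)}+\sigma)\ \le\ 2u\sigma+2\sum_j|X_j|+r\sigma+\sigma^2.$$
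This gives the required bound. ∎

**Theorem 4.5.** *The set $S_\tau$ can be listed deterministically in time $\widetilde O(m^{43}+|S_\tau|)$.*

*Proof.* Compute the sets $F(q)$ and $U_v$ by Lemma 4.1. Record the standard words at the root that have weight at most $\tau$. They belong to $S_\tau$, and they include every word of $S_\tau$ without an index.

Now consider an inner node $v$. Sort $U_{v'}\times U_{v''}$ by weight as $z_0,\dots,z_{u-1}$, where $u\le m^2\theta^2=m^{14}$. Determine which $z_i$ lie in which sets $L(q)$ with $q\in Q_v$. List the rich contexts at $v$ by Lemma 4.3. For each such context $\xi$, compute $I(\xi)$, and use binary search to find the number $t(\xi)$ of words $z_i$ of weight at most $\tau-\mathrm{wt}(\xi)$. Group the contexts by $t(\xi)$.

For each $t=1,\dots,u$, apply Lemma 4.4 to the sets
$$C_q=\{i<t:z_i\in L(q)\}\qquad(q\in Q_v)$$
and to the sets $I(\xi)$ with $t(\xi)=t$. Add empty sets so that there are $m$ sets $C_q$. By (1), the union obtained for $\xi$ is
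$$X(\xi)=\{i<u:\xi z_i\in S_\tau\}.$$
Record all the words $\xi z_i$ with $i\in X(\xi)$. They belong to $S_\tau$, and by Lemma 4.2 they include every word of $S_\tau$ with index $v$.

The words recorded at $v$ are distinct, so $\sum_\xi|X(\xi)|\le|S_\tau|$. Lemma 4.3 gives $r_vm^6\le|S_\tau|$. The time spent at $v$ is therefore
$$\widetilde O\big(m^{14}+|S_\tau|+r_vm^6+u(mu^2+um^6+m^{12})\big)=\widetilde O(m^{43}+|S_\tau|).$$
There are fewer than $n$ inner nodes, and each word is recorded at most $n$ times. A final sort removes the repetitions. ∎

## 5. Enumeration in a prescribed order

Theorem 4.5 bounds only the total time. In this section we obtain a bound on the delay by applying it to portions of the output that are large enough to pay for the additive term. We do not know the sizes of these portions in advance, so we run the algorithm with a time limit.

Suppose we are given $\ell$ networks from Lemma 3.2, for the same $Y$, $B$ and weights. Each has at most $n$ nodes and size at most $m$. The *answers* are the mappings $Y\to B$ represented in at least one of them. Put $M=m^{43}$. From now on, $\widetilde O$ hides a factor polynomial in $\ell+n+b+\log m$.

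**Observation 5.1.** *There are a procedure* List *and an explicitly computable $D=\widetilde O(1)$ with the following property. Given $\tau$ and a set of permitted values for each $y\in Y$,* List *returns the answers of weight at most $\tau$ that use only permitted values. They are sorted by weight and then lexicographically. If there are $s$ such answers, it takes time at most $D(M+s)$.*

Indeed, we delete the forbidden leaf states, apply Theorem 4.5 to each network, and sort the results to remove repetitions.

**Lemma 5.2.** *The answers can be enumerated in any given lexicographic order with preprocessing time and space $\widetilde O(M)$ and delay $\widetilde O(1)$.*

*Proof.* Set all weights and $\tau$ to 0. Encode the answers as bit strings of length $\lambda=|Y|\lceil\log_2|B|\rceil=\widetilde O(1)$, preserving the order. Prescribing a prefix $p$ of this string amounts to prescribing a set of permitted values for each $y$. Call the following procedure on the empty string.

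> **Algorithm** Search$(p)$
> *Step 1.* Run List on the answers with prefix $p$, for time at most $2DM$.
> *Step 2.* If it finishes, append its result to the output.
> *Step 3.* Otherwise call Search$(p0)$ and then Search$(p1)$.

A call *succeeds* if Step 2 applies, and *fails* otherwise. If the call on $p$ fails, then more than $M$ answers have prefix $p$, and in particular $|p|<\lambda$. So the recursion terminates. The successful calls partition the answers and produce them in lexicographic order.

**Claim.** *Any $3\lambda+2$ consecutive calls produce more than $M$ answers.*

The call after a successful call is on a string that ends in 1 and is no longer than the previous string. It is strictly shorter if the previous string also ends in 1. Hence at most $\lambda+1$ consecutive calls succeed, and one of the first $\lambda+2$ calls fails.

After a failing call on $p$, either one of the next two calls fails on a string of length $|p|+1$, or these two calls succeed on $p0$ and $p1$. The first alternative can occur at most $\lambda-1$ times in succession. Within $2\lambda$ further calls we therefore meet successful calls on both children of a failing string. Together they produce more than $M$ answers. This proves the claim.

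Divide the computation into phases of $3\lambda+2$ calls, the last phase possibly being shorter. A phase takes time and space $\widetilde O(M)$. Perform the first phase during preprocessing and store its answers. While the stored answers of one phase are being output, perform the next phase. By the claim, $\widetilde O(1)$ work per answer suffices to finish it in time. We keep only the answers of two phases, the recursion stack, and the memory of one run of List. ∎

**Lemma 5.3.** *Suppose distinct answers have distinct weights. Then the answers can be enumerated by increasing weight with preprocessing time $\widetilde O(M)$ and delay $\widetilde O(1)$.*

*Proof.* Let $s(\tau)$ be the number of answers of weight at most $\tau$. We first show that, for $K\ge M$, we can compute either all the answers or the $K$ lightest ones in time $\widetilde O(K)$.

Say that $\tau$ *succeeds* if List, with bound $\tau$ and all values permitted, finishes in time $2DK$. This is the case whenever $s(\tau)\le K$. We regard $-1$ as succeeding, with the empty list. If $2^b-1$ succeeds, we have all the answers. Otherwise perform a binary search, keeping a lower endpoint that succeeds and an upper endpoint that does not. After $O(b)$ runs we have a successful $\tau$ such that $\tau+1$ does not succeed. Then $s(\tau+1)>K$. As the weights are distinct, $s(\tau)\ge K$, so the list for $\tau$ contains the $K$ lightest answers.

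In phase $i$, perform this computation with $K=2^iM$, and discard the answers supplied by earlier phases. Phase 0 is the preprocessing. If a phase obtains all the answers, we output its new answers and stop. Otherwise phase $i$ supplies at least $2^{i-1}M$ new answers. We output them while performing phase $i+1$, which takes time $\widetilde O(2^{i+1}M)$. Again $\widetilde O(1)$ work per answer suffices. ∎

Unlike the lexicographic algorithm, this one uses space that grows with the number of answers already output.

**Theorem 5.4.** *Let $\mathcal Q$ be a class of queries whose cores have bounded submodular width. Then $\mathrm{CQE}(\mathcal Q)$ is solvable with polylogarithmic delay in any lexicographic order, using space $f(\mathbb A)N^{O(1)}$. Moreover, $\mathrm{RCQE}(\mathcal Q)$ is solvable with polylogarithmic delay.*

*Proof.* Replace the query by its core, and apply Theorem 2.2 and Lemma 3.2. We obtain networks that together represent exactly the answers. For some computable $f$, they satisfy $\ell,n\le f(\mathbb A)$ and $m\le f(\mathbb A)N^{O(1)}$. Lemma 5.2 gives the first statement.

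For the second, identify $B$ with $\{0,\dots,|B|-1\}$ and replace $\mathrm{wt}_{y_i}(d)$ by
$$\mathrm{wt}_{y_i}(d)\,|B|^k+d\,|B|^{k-i}.$$
Distinct answers now have distinct weights, and the new order refines the old one. We can take $b=O(\beta+k\log N+1)$ and apply Lemma 5.3. ∎

**Corollary 5.5.** *For queries of tree width at most a fixed $w$, lexicographic and ranked enumeration are possible with preprocessing polynomial in the size of the input and delay $(|A|+\beta+\log N)^{O(1)}$.*

*Proof.* Compute a decomposition of width at most $w$ with $O(|A|)$ nodes [7]. As the table of a bag, take all homomorphisms to $\mathbb B$ from the substructure it induces. Lemma 3.2 gives one network with $O(|A|)$ nodes and polynomial size. Continue as in Theorem 5.4. ∎

In particular, one polynomial bound on the preprocessing suffices to enumerate all star queries with polylogarithmic delay.

## 6. Hardness results

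We now show that the width condition cannot be relaxed for ranked enumeration, or for self-join-free queries.

For a class $\mathcal H$ of hypergraphs, an instance of $\mathrm{CSP}(\mathcal H)$ consists of $H\in\mathcal H$, a domain $\Delta$, and an explicit set $C_e$ of mappings $e\to\Delta$ for each edge $e$. A solution is a mapping $V(H)\to\Delta$ whose restriction to each edge $e$ lies in $C_e$. Marx [23] proved that if $\mathcal H$ is recursively enumerable and has unbounded submodular width, then $\mathrm{CSP}(\mathcal H)$ is not fixed-parameter tractable with parameter $H$, unless the Exponential Time Hypothesis fails.

The following reduction is the usual product construction for cores [19, 12], with weights used to fix the free elements.

**Lemma 6.1.** *Let $(\mathbb A,Y)$ have core $\mathbb A'$. From a CSP instance on the hypergraph of $\mathbb A'$, we can construct in polynomial time a structure $\mathbb B$ and weights in $\{0,1\}$ such that the instance has a solution if and only if the query has an answer of weight 0. If the query is self-join-free, every answer has weight 0.*

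*Proof.* Let $B=A'\times\Delta$. For every tuple $(a_1,\dots,a_r)\in R^{\mathbb A'}$ and every $g\in C_{\{a_1,\dots,a_r\}}$, put
$$\big((a_1,g(a_1)),\dots,(a_r,g(a_r))\big)$$
into $R^{\mathbb B}$. Let $\mathrm{wt}_y(a,d)$ be 0 if $a=y$, and 1 otherwise. The first projection $\pi$ is a homomorphism $\mathbb B\to\mathbb A'$.

A solution $g$ gives the homomorphism $a\mapsto(a,g(a))$ from $\mathbb A'$ to $\mathbb B$, and hence an answer of weight 0. Conversely, by Observation 2.1, an answer of weight 0 extends to a homomorphism $h:\mathbb A'\to\mathbb B$ such that $\alpha=\pi\circ h$ fixes $Y$ pointwise. Then $\alpha$ is an automorphism. The homomorphism $h\circ\alpha^{-1}$ has the form $a\mapsto(a,g(a))$, and $g$ is a solution.

If the query is self-join-free, its only endomorphism is the identity. Thus $\mathbb A'=\mathbb A$, and $\pi\circ h$ is the identity for every homomorphism $h:\mathbb A\to\mathbb B$. ∎

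**Theorem 6.2.** *Assume the Exponential Time Hypothesis, and let $\mathcal Q$ be a recursively enumerable class of queries. The following are equivalent.*

1. *The cores of the queries in $\mathcal Q$ have bounded submodular width.*
2. *$\mathrm{RCQE}(\mathcal Q)$ is solvable with polylogarithmic delay.*
3. *A lightest answer can be found, or the absence of answers reported, in time $f(\mathbb A)(N+\beta)^{O(1)}$ for a computable $f$.*

*If all the queries are self-join-free, and hence their own cores, these are also equivalent to:*

4. *$\mathrm{CQE}(\mathcal Q)$ is solvable with polylogarithmic delay.*

*Proof.* By Theorem 5.4, (1) implies (2) and (4). Clearly (2) implies (3).

Let $\mathcal H$ be the class of hypergraphs of the cores, which is recursively enumerable. Given an instance of $\mathrm{CSP}(\mathcal H)$ with hypergraph $H$, enumerate $\mathcal Q$ until a query appears whose core has a hypergraph isomorphic to $H$. The time for this, and the size of the query, are bounded by a computable function of $H$. Now apply Lemma 6.1. Under (3), the weight of a lightest answer decides the instance. Under (4), for self-join-free queries, the existence of a first answer decides it. In either case $\mathrm{CSP}(\mathcal H)$ is fixed-parameter tractable, and Marx's theorem gives (1). ∎

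For classes of bounded arity, bounded submodular width is the same as bounded tree width. The same proof then works under the assumption $\mathrm{FPT}\neq\mathrm W[1]$, with Grohe's theorem [19] in place of Marx's.

Our last result explains the use of fast matrix multiplication. Even for stars, any polynomial saving over a delay linear in $|B|$ beats exhaustive search for cliques.

**Proposition 6.3.** *Suppose that all star queries can be enumerated with preprocessing $f(k)N^c$ and delay $f(k)|B|^{1-\varepsilon}$, where $0<\varepsilon<1$. Then, for every fixed $k\ge2c$, a $(k+1)$-clique in a graph with $\nu$ vertices can be detected in time $\nu^{k+1-\varepsilon}\log^{O(1)}\nu$.*

*Proof.* Let every $R_i^{\mathbb B}$ be the edge relation of the graph, so that $N=O(\nu^2)$ up to a logarithmic factor. The answers are the $k$-tuples of vertices that have a common neighbour. The graph has a $(k+1)$-clique if and only if one of these tuples is a $k$-clique. There are at most $\nu^k$ answers, and each is checked with $O(k^2)$ lookups in the adjacency matrix. ∎

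The known algorithms that detect cliques with such a polynomial saving all rely on fast matrix multiplication.
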